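# Perfect elastic shields, and the failure of identifiability in elasticity imaging

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$ and at every prescribed frequency, we construct an isotropic elastic shell that keeps the region it encloses exactly free of strain under every exterior loading. At positive frequency, the enclosed material must avoid a discrete set of resonances. The shell has prescribed density and Poisson ratio, and its Young modulus is bounded above and away from zero. Consequently bounded elastic moduli are not determined by the displacement and stress fields, known throughout the body, of all boundary experiments. The elastic Calderón problem also has a negative answer for bounded isotropic coefficients, including in the plane.

## 1. Introduction

Fix $d\ge 2$, a frequency $\omega\ge0$, and a measurable density with $0<\rho_0\le\rho\le\rho_1$. Put $m=\omega^2\rho$. An *elasticity tensor* is a bounded, measurable, uniformly positive field $A(x)$ of symmetric linear maps on the space $\mathrm{Sym}$ of symmetric matrices. A *solution* is a displacement $u\in H^1$ with
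$$\operatorname{div}\big(A\varepsilon(u)\big)+mu=0,\qquad \varepsilon(u)=\tfrac12(\nabla u+\nabla u^T).$$

Elasticity imaging seeks $A$ from interior measurements of solutions. Aquino and Bonnet [1] pose this problem for bounded measurable tensors and study the modified error in constitutive equation (MECE) functional. They analyze its stationarity system and its asymptotic convexity. Underlying their method, and every other, is the question of whether sufficiently abundant data determine $A$. We show that they do not.

Fix any constant elasticity tensor $A_0$, for example an isotropic one.

**Theorem 1 (perfect shield).** Let $H\Subset H'$ be concentric open cubes. There is a measurable scalar function $\gamma$ on $H'\setminus H$, bounded above and below by positive constants, with the following properties. Let $A$ be any elasticity tensor on a domain $\Omega\supset H'$ with $A=\gamma A_0$ on $H'\setminus H$.

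* (a) If $\omega=0$, every solution in $\Omega$ is a rigid motion in $H$.
* (b) If $\omega>0$, every solution is the sum of a solution vanishing in $H$ and a solution vanishing outside $H'$.
* (c) If $\omega>0$, there is $a>0$, independent of $A$, such that every solution vanishes in $H$ whenever $A\ge a\,\mathrm{Id}$ on $H$. For arbitrary $A$, every solution vanishes in $H$ after $A|_H$ is multiplied by any $t$ outside a discrete subset of $(0,\infty)$.

**Corollary.** Let $H'\Subset\Omega$. Consider all tensors with given values outside $H$ that equal $\gamma A_0$ on $H'\setminus H$.

1. They all have the same set of displacement–traction pairs on $\partial\Omega$.
2. If $\omega=0$, they all have the same solutions in $\Omega$, with the same stresses. If $\omega>0$, this holds for all those with $A\ge a\,\mathrm{Id}$ on $H$.
3. For exact data from any collection of boundary experiments on one of the tensors in (2), each tensor in (2) is a global minimizer of the MECE functional, with value zero.

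Indeed, a solution with no strain in $H$ remains a solution, with the same stress, when $A$ is changed in $H$. In particular, unique continuation, which is invoked in [1, §3.1], fails for bounded isotropic tensors in every dimension $d\ge2$.

The main tool is an exact realization theorem. Throughout, $p=4d$.

**Theorem 2 (exact realization).** Let $Q$ be a cube. Let $u_i\in W^{1,p}(Q;\mathbb R^d)$ and $\sigma_i\in L^p(Q;\mathrm{Sym})$, $1\le i\le M$, satisfy $\operatorname{div}\sigma_i+mu_i=0$. Suppose that the matrix $\big(\int_Q\sigma_i:\varepsilon(u_j)\big)_{ij}$ is symmetric and positive definite. Then there are a scalar $\gamma$, bounded above and below by positive constants, and solutions $\hat u_i$ for $\gamma A_0$ that have exactly the boundary displacements $u_i$ and boundary tractions $\sigma_i n$.

Thus force balance, reciprocity and positivity of work are the only constraints on finitely many sufficiently regular static boundary experiments.

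### Previous results

*Interior data.* Uniqueness and stability are known under regularity or nondegeneracy hypotheses on the coefficients and fields [2–4].

*Boundary data.* Smooth Lamé parameters are determined by boundary measurements in two dimensions [5]. The three-dimensional case was settled in 2026 [6, 7], also at a fixed positive frequency [8]. Unique continuation holds when the shear modulus is Lipschitz [9].

*Bounded coefficients.* For scalar conductivities in the plane, Astala and Päivärinta proved uniqueness [10]. OpenAI recently constructed two bounded scalar conductivities in three dimensions with the same boundary data [11]. Chen, Jiang, Liu and Tao extended this to $d\ge3$ and to low fractional regularity [12]. The construction in [11] realizes two Cauchy pairs exactly and forces each solution to have equal averages on a nested family of surfaces. It then changes the conductivity by a conformal factor, which also changes the solutions.

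*Cloaking.* Exact cloaks obtained by change of variables have degenerate anisotropic coefficients [13]. In elasticity, changes of variables also lead outside the usual class of constitutive laws [14].

To my knowledge, the following are new:

* an exact shield for an open region, against all loads, with uniformly elliptic coefficients;
* non-identifiability of elastic moduli from the interior fields of all boundary experiments;
* nonuniqueness in the elastic Calderón problem for uniformly elliptic isotropic bodies, so that the theorem of [10] has no elastic analogue;
* Theorem 2.

Our $\gamma$ has structure at infinitely many scales and depends on $\omega$ and $\rho$. Its contrast is finite but is not estimated. The shield hides its contents; we do not claim that it is itself undetectable.

### Plan and sources of ideas

Section 3 approximates nonlocal energies by elastic ones, with contrast tending to infinity. This follows the idea of Camar-Eddine and Seppecher [15] in three dimensions and of spring-network synthesis [16]. We prove the version we need, which includes the plane.

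Section 4 turns approximation into exact realization at bounded contrast. We realize the data in most of a cube and leave the error in a thin layer of small cubes. Each small cube is given enough energy for the step to be repeated with the same constants.

Section 5 handles infinitely many loads at once, using a finite element space that is refined toward $\partial H$. Its stresses are equilibrated locally, in the spirit of Ladevèze and Leguillon [17]. Section 6 concludes by reciprocity, which is also used in [11] to constrain all solutions.

## 2. Preliminaries

It suffices to treat real functions. Let $\mathcal R$ be the space of infinitesimal rigid motions, and let $O$ be a bounded connected Lipschitz domain.

A *field* on $O$ is a pair $(u,\sigma)\in H^1(O;\mathbb R^d)\times L^2(O;\mathrm{Sym})$ with $\operatorname{div}\sigma+mu=0$. No constitutive law is assumed. A field $(w,\tau)$ is *null* if $w\in H^1_0(O)$ and
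$$\int_O\tau:\varepsilon(v)=\int_O mw\cdot v\qquad\text{for all }v\in H^1(O).$$
Null fields extend by zero to null fields. Adding one preserves the boundary displacement and traction.

For a tuple $z=(u_i,\sigma_i)_{i\le M}$, define the *work matrix* $b_O(z)_{ij}=\int_O\sigma_i:\varepsilon(u_j)$. If $\hat z$ is obtained from a tuple of fields $z$ by adding null fields, integration by parts gives
$$b_O(\hat z)_{ij}-b_O(z)_{ij}=\int_O m(\hat u_i\cdot\hat u_j-u_i\cdot u_j).\tag{2.1}$$
In particular, symmetry of $b_O$ is preserved.

We use two standard facts.

**(D)** If $F\in W^{1,p'}(O)^*$ vanishes on $\mathcal R$, then $F(v)=\int_O\tau:\varepsilon(v)$ for some $\tau\in L^p(O;\mathrm{Sym})$ with $\|\tau\|_p\le C\|F\|$. This follows from Korn's inequality and the Hahn–Banach theorem.

**(B)** Let $\psi\ge0$ be a nonzero bump function. Every functional on $\mathcal R$ has the form $r'\mapsto\int\rho\psi r\cdot r'$ for a unique $r\in\mathcal R$, with bounds uniform in $\rho$.

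Rescaling a cube or ball of size $h$ to unit size, and dividing $u$ by $h$, preserves strain and stress and multiplies $m$ by $h^2$. All our sets have bounded size. Thus after rescaling $m=\kappa\rho$, with $0\le\kappa\le\kappa_0$ and $\rho_0\le\rho\le\rho_1$. Constants in Section 4 are uniform over this class. Put $\bar m=\kappa_0\rho_1$.

## 3. Approximating nonlocal energies

Let $D$ be an open cube. For bounded $\gamma\ge0$ put
$$E_\gamma(v)=\int_D\gamma A_0\varepsilon(v):\varepsilon(v).$$

We consider lower semicontinuous quadratic forms with values in $[0,\infty]$. Recall that $q_j\to q$ in the *Mosco sense* if:

* $\liminf q_j(v_j)\ge q(v)$ whenever $v_j\rightharpoonup v$;
* each $v$ has a recovery sequence, meaning $v_j\to v$ strongly with $q_j(v_j)\to q(v)$.

On a separable Hilbert space this convergence is metrizable, and increasing sequences converge to their supremum [18]. Adding a fixed bounded form clearly preserves convergence.

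**Proposition 3.** Let $\ell_k(v)=\int_D\tau_k:\varepsilon(v)$ with $\tau_k\in C_c^\infty(D;\mathrm{Sym})$, $1\le k\le N$. Then $\sum_k\ell_k^2$ is a Mosco limit on $H^1(D)$ of forms $E_{\gamma_j}$.

*Proof.* For a closed subspace $V\subset H^1(D)$, let $\mathcal K(V)$ be the Mosco closure of the forms $E_\gamma|_V$. Put $\mathcal K=\mathcal K(H^1(D))$. These sets are cones. Approximating first $q'$ and then $q$ shows that
$$q,q'\in\mathcal K(V),\quad q'\text{ bounded}\quad\Longrightarrow\quad q+q'\in\mathcal K(V).\tag{3.1}$$
So it suffices to treat one functional.

Let $P\subset D$ be a finite union of disjoint closed balls. Let $V_P$ consist of the displacements that are rigid on each ball. Let $I_P$ be $0$ on $V_P$ and $\infty$ elsewhere. Since $E_{\gamma+k1_P}\uparrow E_\gamma+I_P$,
$$q\in\mathcal K(V_P)\quad\Longrightarrow\quad q+I_P\in\mathcal K.\tag{3.2}$$

**Step 1: one spring.** *Suppose that the segment joining the centers $x,y$ of two balls of $P$ meets no other ball. Let $\ell(v)=(v(y)-v(x))\cdot(y-x)/|y-x|$. Then $\ell^2\in\mathcal K(V_P)$.*

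In the plane a straight fiber would constrain $v$ along its whole length, so we use a ladder. Take $x=0$ and $y=le_1$. For a large integer $n$ set $\eta=l/n$ and $\Theta=\eta^{-3/4}$. In the $(e_1,e_2)$-plane define
$$X_k=\eta\big(k,(-1)^k\big),\qquad Y_k=\eta\big(k,\,4+(1+\Theta^{-1})(-1)^k\big),$$
$$f_k=(\Theta+1)\frac{X_{k+1}-X_k}{\eta},\qquad g_k=-\Theta\,\frac{Y_{k+1}-Y_k}{\eta}.$$
Then $f_k+g_k=e_1$. For $0\le k<n$, cell $k$ consists of the three bars
$$[X_k,X_{k+1}],\qquad[Y_k,Y_{k+1}],\qquad[X_{k+1},Y_{k+1}].$$
For a bar $\beta=[X,Y]$ with unit direction $t_\beta$, write $\Delta_\beta v=(v(Y)-v(X))\cdot t_\beta$ for its elongation. Define tensions $s_\beta$ on the three bars by $s_\beta t_\beta=f_k$, $g_k$ and $f_k-f_{k+1}$ respectively. Then
$$\sum_{\beta\in\text{cell }k}s_\beta\Delta_\beta v=J_{k+1}(v)-J_k(v),\tag{3.3}$$
where
$$J_k(v)=f_k\cdot v(X_k)+g_k\cdot v(Y_k)=e_1\cdot v(X_k)+g_k\cdot\big(v(Y_k)-v(X_k)\big).$$
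The end nodes lie inside $P$ and $\Theta\eta\to0$. Hence $\ell_\eta:=J_n-J_0$ tends to $\ell$ in norm on $V_P$.

*The coefficient.* Select one bar $\beta_*$ at distance from $P$ bounded below independently of $\eta$. Choose $k_\beta>0$ with
$$\sum_\beta s_\beta^2/k_\beta=1,\qquad s_{\beta_*}^2/k_{\beta_*}=1-\eta.$$
Let $\zeta_r$ be a nonnegative radial mollifier of small radius $r$, and let $\mu_\beta$ be length measure on $\beta$ convolved with $\zeta_r$. Set
$$\nu_\beta=A_0^{-1}(t_\beta\otimes t_\beta):(t_\beta\otimes t_\beta),\qquad \gamma_{\eta,r}=\sum_\beta k_\beta\nu_\beta|\beta|\,\mu_\beta .$$
We have $\Delta_\beta(v*\zeta_r)=\int(t_\beta\otimes t_\beta):\varepsilon(v)\,\mu_\beta$. For $v\in V_P$, mollification does not change the values at the end nodes. Two applications of Cauchy–Schwarz therefore give
$$E_{\gamma_{\eta,r}}(v)\ge\sum_\beta k_\beta\big(\Delta_\beta(v*\zeta_r)\big)^2\ge\ell_\eta(v)^2\qquad(v\in V_P).$$
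This proves the lower bound.

*Recovery at the nodes.* Let $v$ be smooth on $\overline D$ and rigid near each ball. Such functions are dense in $V_P$. Put
$$c_\beta=\ell_\eta(v)1_{\beta=\beta_*}-s_\beta\Delta_\beta v,$$
and let $\Sigma_k$ be the sum of the $c_\beta$ over cells $0,\dots,k-1$. By (3.3), all $c_\beta$ and $\Sigma_k$ are $O(1)$, and they vanish in a fixed neighborhood of $P$.

Define planar vectors $w$ at the nodes by $w(X_0)=w(Y_0)=0$ and, for $k\ge1$,
$$f_k\cdot w(X_k)=\Sigma_k,\qquad f_{k-1}\cdot w(X_k)=\Sigma_{k-1}+c_{[X_{k-1},X_k]},$$
$$g_k\cdot w(Y_k)=0,\qquad g_{k-1}\cdot w(Y_k)=c_{[Y_{k-1},Y_k]}.$$
After division by $\Theta$ these systems are uniformly nondegenerate, so $w=O(\Theta^{-1})$. By construction, $s_\beta\Delta_\beta w=c_\beta$ on the first two bars of each cell. Since $J_k(w)=\Sigma_k$, (3.3) gives the same identity on the third. Thus $v+w$ has elongation $\ell_\eta(v)/s_{\beta_*}$ on $\beta_*$ and zero elongation on every other bar.

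Interpolate $v+w$ affinely along the bars. Its difference from $v$ has size $O(\Theta^{-1})$ and Lipschitz constant $O((\Theta\eta)^{-1})$. Extend this difference with the same bounds, so that it vanishes near $P$ and outside the $\eta$-neighborhood of the ladder. We obtain a Lipschitz $v^\eta\in V_P$ with
$$\|v^\eta-v\|_{H^1}^2\le C\eta^{d-1}(\Theta\eta)^{-2}=C\eta^{d-3/2}\to0 .$$

*Recovery in the tubes.* Fix $\eta$. For each bar there is an affine map $L_\beta$ that agrees with $v^\eta$ on $\beta$ and satisfies
$$\varepsilon(L_\beta)=\frac{\Delta_\beta v^\eta}{\nu_\beta|\beta|}\,A_0^{-1}(t_\beta\otimes t_\beta).$$
Indeed, this strain gives the correct elongation, and a rotation supplies the transverse derivative. For bars near $P$ take $L_\beta=v$.

Replace $v^\eta$ by $L_\beta$ in the $r$-tube around $\beta$, except within distance $Cr$ of the nodes, using a cutoff at scale $r$. Since $L_\beta-v^\eta=O(r)$ there, the resulting functions $v^{\eta,r}\in V_P$ are Lipschitz uniformly in $r$. They tend to $v^\eta$ in $H^1$. The neighborhoods of the nodes have $\mu_\beta$-mass $O(r)$, so
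$$\lim_{r\to0}E_{\gamma_{\eta,r}}(v^{\eta,r})=\sum_\beta k_\beta(\Delta_\beta v^\eta)^2=\frac{\ell_\eta(v)^2}{1-\eta}.$$
A diagonal choice of $r$, over a countable dense set of $v$, completes Step 1.

**Step 2: any functional of the balls.** *If a linear functional $\ell$ on $V_P$ depends only on $v|_P$ and vanishes on $\mathcal R$, then $\ell^2+I_P\in\mathcal K$.*

If all elongations between interior points of $P$ vanish, then $v|_P$ is a single rigid motion. Hence $\ell$ is a finite linear combination of such elongations. Joining the segments by further segments with coefficient zero, we write
$$\ell(v)=\sum_{k=0}^{n-1}s_k\,t_k\cdot\big(v(x_{k+1})-v(x_k)\big),$$
where the $x_k$ lie in the interior of $P$ and $t_k$ is the direction of $x_{k+1}-x_k$. Since $\mathcal K$ is closed, we may perturb $\ell$. So assume that all $s_k\ne0$ and that the $x_k$ are distinct, with no three collinear.

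For $0<k<n$ set $F_k=s_{k-1}t_{k-1}-s_kt_k$ and $y_k=x_k+\lambda F_k$. Consider the truss with bars $[x_k,x_{k+1}]$ and $[x_k,y_k]$. For small $\lambda>0$, the point $y_k$ lies in the same open ball as $x_k$, and no bar contains a third node. Call $x_0$, $x_n$ and the $y_k$ *terminal*, and the other nodes *hidden*.

Put tiny balls around all the nodes. By Step 1, (3.1) and (3.2), the form $\sum_\beta(\Delta_\beta v)^2$, with rigidity imposed on these tiny balls, belongs to $\mathcal K$.

Now shrink the hidden balls to points. Points have zero $H^1$-capacity, so the values of $v$ near them can be changed freely at arbitrarily small $H^1$ cost. The Mosco limit is therefore the minimum of $\sum_\beta(\Delta_\beta v)^2$ over the hidden displacements, with rigidity imposed on the terminal balls.

At each hidden node, three pairwise nonparallel bars meet. Hence the tensions that balance at all hidden nodes form a one-dimensional space, spanned by $(s_k,|F_k|)$. By orthogonal projection, the minimum is a positive multiple of
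$$\Big(s_{n-1}t_{n-1}\cdot v(x_n)-s_0t_0\cdot v(x_0)+\sum_{0<k<n}F_k\cdot v(y_k)\Big)^2.$$
Add $E_{j1_P}$ and let $j\to\infty$. On $V_P$ we have $F_k\cdot v(y_k)=F_k\cdot v(x_k)$, so the displayed form equals $\ell^2$.

**Step 3: removing the balls.** Write the given functional as $\ell(v)=\int f\cdot v$, where $f=-\operatorname{div}\tau$. Divide $D$ into cubes $Q$ of side $h$. Let $P$ consist of the concentric balls of radius $\theta h$, with $\theta<1/4$. Let $r_Q(v)$ be the $L^2$ projection of $v$ onto $\mathcal R$ on the ball in $Q$, and put
$$\ell_h(v)=\sum_Q\int_Qf\cdot r_Q(v).$$
By Step 2, $\ell_h^2+I_P\in\mathcal K$. The Korn–Poincaré inequality gives $\|\ell_h-\ell\|\le C(\theta)h$. A smooth $v$ can be made constant on every ball with $H^1$ error $O(\theta^{d/2})$. Letting $\theta\to0$ and $C(\theta)h\to0$ gives $\ell_h^2+I_P\to\ell^2$. ∎

## 4. Exact realization

For a tuple on a cube or ball $O$, put
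$$[z]_O=\max_i\Big(\frac1{|O|}\int_O\big(|\varepsilon(u_i)|+|\sigma_i|+\operatorname{diam}(O)\,|\operatorname{div}\sigma_i|\big)^p\Big)^{1/p}.$$
A tuple of fields on a cube $Q$ is *$K$-admissible with amplitude $s$* if
$$b_Q(z)\text{ is symmetric},\qquad b_Q(z)\ge s^2|Q|\,I,\qquad [z]_Q\le Ks.$$
Constants in this section may depend on the number $M$ of fields.

### 4.1 Moving work across a face

A *port* is a ball $B$ divided into halves $B^\pm$ by a coordinate hyperplane. In the unit port, fix smooth $w_i^0$ and smooth divergence-free symmetric $\tau_i^0$, compactly supported in $B$, with
$$\int_{B^+}\tau_i^0:\varepsilon(w_j^0)=|B|\,\delta_{ij}.$$
To obtain them, take $M$ disjoint small balls centered on the hyperplane, say $x_1=0$. In each, use a stress whose only nonzero entries are $\tau_{11}=\partial_2^2\phi$, $\tau_{22}=\partial_1^2\phi$ and $\tau_{12}=\tau_{21}=-\partial_1\partial_2\phi$. Choose the bump $\phi$ so that the traction on the hyperplane is nonzero, and then choose $w_i^0$ in the same ball.

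Transfer these functions to other ports by scaling, and define
$$\Pi(z)_{ij}=\frac1{|B|}\int_{B^+}\tau_i^0:\varepsilon(u_j).$$

**Lemma 4.** There are constants $c_1,C_1>0$ such that the following hold for any tuple $z$ of fields on a port $B$.

1. *Opening.* If $[z]_B\le c_1s$, we can add null fields on $B$ so that $[z]_B\le C_1s$ and $|\Pi(z)-sI|\le s/4$. This changes $b_B$ by a symmetric positive semidefinite matrix.
2. *Transfer.* Suppose $|\Pi(z)-sI|\le s/2$, and let $X$ be any $M\times M$ matrix. We can add null fields with zero displacement and with $[\,\cdot\,]_B\le C_1|X|/s$ so that $b_{B^\pm}$ changes by $\pm|B|X$.

*Proof.* Rescale to the unit ball. Choose a bump $\psi$ supported away from the $w_i^0$ and $\tau_i^0$. By (B), choose $w_i=w_i^0-\psi r_i$ with $\int\rho w_i\cdot r=0$ for all $r\in\mathcal R$. By (D), complete $w_i$ to a null field of bounded size. Add $s$ times this field to $(u_i,\sigma_i)$. This adds $sI$ to $\Pi$.

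For $\xi\in\mathbb R^M$ write $w_\xi=\sum\xi_iw_i$, and similarly $u_\xi$. By (2.1), the change in $b_B\xi\cdot\xi$ is
$$\int m\big(s^2|w_\xi|^2+2s\,w_\xi\cdot(u_\xi-r)\big)$$
for any $r\in\mathcal R$. By Korn's inequality it is at least $\kappa(cs^2-Cs[z]_B)|\xi|^2$. This proves (1) for small $c_1$.

For (2), add $\sum_k(X\Pi^{-1})_{ik}\tau_k^0$ to $\sigma_i$. ∎

When two cubes share a face of the smaller one, we place a port at the center of that face. Its radius is one eighth of the smaller side. In all our decompositions these ports are disjoint.

### 4.2 The refinement step

**Lemma 5.** There is $K_*$ such that for every $K\ge1$ there is $\Lambda(K)$ with the following property. Let $z$ be $K$-admissible with amplitude $1$ on the unit cube $Q$. After adding null fields, $Q$ splits into a concentric cube $D$ and a layer $L$ of finitely many small cubes, such that:

* On $D$, $\sigma_i=\gamma A_0\varepsilon(u_i)$ for all $i$, with $\Lambda^{-1}\le\gamma\le\Lambda$ and $\|\varepsilon(u_i)\|_{L^2(D)}\le\Lambda$.
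* On each small cube the tuple is $K_*$-admissible with amplitude $s\ge1$, where $s^2|L|\le\frac14$.

The essential point is that $K_*$ does not depend on $K$.

*Proof.* **Step 1: supplying the layer.** Let $1/h$ be a large integer. Put $D=(h,1-h)^d$ and $L=Q\setminus\overline D$. Tile $L$ by cubes $Q'$ of side $h$. Place ports on all faces between two such cubes, and on all faces between such a cube and $D$.

On each small cube and each port, $[z]\le CKh^{-d/p}$. We can therefore open all ports with $s=C'Kh^{-d/p}\ge1$. Since $p=4d$, we have $s^2|L|\le CK^2h^{1/2}$. Fix $h=h(K)$ so that this is at most $\frac14$.

Now $|b_{Q'}|\le Cs^2|Q'|$. Transfer $b_{Q'}-2s^2|Q'|I$ from each $Q'$ to $D$, along a path through at most $d$ ports. Each port is used a bounded number of times. The total $b_Q$ remains symmetric and at least $I$. We obtain
$$b_{Q'}=2s^2|Q'|I,\qquad[z]_{Q'}\le C_2s,\qquad b_D=b_D^T\ge\tfrac12I,\tag{4.1}$$
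where $C_2$ is independent of $K$. Set $K_*=3C_2$.

**Step 2: compactness.** Suppose that no $\Lambda(K)$ exists. Then there are coefficients $m_n=\kappa_n\rho_n$ and tuples $z_n=(u_n,\sigma_n)$ for which $\Lambda=n$ fails. We suppress the index $i$ where possible. Apply Step 1 to each tuple. By Korn's inequality, there are tuples $r_n$ of rigid motions such that, along a subsequence,
$$u_n-r_n\rightharpoonup u\ \text{ in }W^{1,p},\qquad (\sigma_n,\operatorname{div}\sigma_n)\rightharpoonup(\sigma,\operatorname{div}\sigma)\ \text{ in }L^p,\qquad m_n\overset{*}{\rightharpoonup}m_\infty .$$
Put $g_n=\operatorname{div}\sigma+m_n(r_n+u)$. Since $\operatorname{div}\sigma_n=-m_nu_n$, we have $g_n\rightharpoonup0$ in $L^p$.

For sequences converging in this way, stress–strain products converge in distributions, by integration by parts and Rellich's theorem. They are bounded in $L^{p/2}$, so their integrals over subcubes converge too. Hence $(u,\sigma)$ satisfies (4.1), and $|\Pi-sI|\le s/4$ at every port.

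We will find one $\gamma$ that works, with bounded fields, for all large $n$. This will be a contradiction.

**Step 3: a nonlocal law for the limit.** Fix a smooth domain $G$ with $D\Subset G\Subset Q$. For $\delta>0$ define
$$\lambda_i(v)=\int_D\big(\sigma_i-\delta A_0\varepsilon(u_i)\big):\varepsilon(v).$$
By (4.1), we can fix $\delta$ so small that the symmetric matrix $\Gamma=(\lambda_i(u_j))$ is positive definite. With $\ell_k=\sum_i(\Gamma^{-1/2})_{ki}\lambda_i$, we have
$$\sum_k\ell_k(u_i)\,\ell_k(v)=\lambda_i(v).\tag{4.2}$$
This identity persists if we append functionals $\int_D\tau:\varepsilon(v)$, with $\tau\in L^p(D)$, that vanish on every $u_i$. We claim that finitely many such functionals, together with a large $T$, give
$$\int_G\delta A_0\varepsilon(v):\varepsilon(v)+\sum_k\ell_k(v)^2+T\int_{G\setminus D}|v|^2\ge(\bar m+3)\int_G|v|^2\tag{4.3}$$
for all $v\in H_0^1(G)$.

Suppose not. Use more and more members of a countable dense family of such functionals, and let $T\to\infty$. Rellich's theorem yields a nonzero $v\in H^1_0(G)$ that vanishes outside $D$ and is annihilated by the whole family. Therefore $\varepsilon(v)=\sum\xi_j\varepsilon(u_j)$ on $D$ for some $\xi$. At a port $B$ on $\partial D$,
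$$\int_{B\cap D}\tau_i^0:\varepsilon(v)=\int_B\tau_i^0:\varepsilon(v)=0.$$
Thus $\Pi\xi=0$, so $\xi=0$ and $v=0$. This contradiction proves (4.3). Fix the $\ell_k$ and $T$.

**Step 4: an actual material.** For $n\le\infty$ put
$$Y_n(w,v)=\int_G\delta A_0\varepsilon(w):\varepsilon(v)+(T1_{G\setminus D}-m_n)\,w\cdot v .$$
Let $\eta>0$. Approximate the stresses defining the $\ell_k$ in $L^p$ by smooth stresses compactly supported in a cube $D'\Subset D$. Call the new functionals $\ell_k'$. For a close approximation, (4.3) holds for the $\ell_k'$ with $\bar m+2$ on the right. The problem
$$Y_\infty(w',v)+\sum_k\ell_k'(u_i+w')\,\ell_k'(v)=\lambda_i(v)\qquad(w',v\in H_0^1(G))\tag{4.4}$$
is then uniformly coercive. By (4.2), its residual at $w'=0$ is small in $W^{-1,p}$. Hence $w'$ is small in $H^1$. It is then small in $W^{1,p}(G)$, by the $L^p$ theory of constant-coefficient strongly elliptic systems on smooth domains [19]. Fix the approximation so that $\|w'\|_{W^{1,p}(G)}\le\eta$.

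Proposition 3 gives $\gamma_j\ge0$ on $D'$ with $E_{\gamma_j}\to\sum_k(\ell_k')^2$. Extend $\gamma_j$ by zero. Mosco convergence also holds on $u_i+H^1_0(G)$, since corrections on $D'$ extend boundedly to $H_0^1(G)$.

By the lower bound in Mosco convergence and Rellich's theorem, for large $j$ inequality (4.3) holds with $E_{\gamma_j}$ in place of $\sum\ell_k^2$ and with $\bar m+1$ on the right. So the problems
$$Y_n(w_n,v)+E_{\gamma_j}(u_i+w_n,v)=\lambda_i(v)+\int_Dg_n\cdot v\qquad(w_n,v\in H^1_0(G))\tag{4.5}$$
are coercive, uniformly in $n$ and in large $j$.

For fixed $j$, the $w_n$ are bounded in $H^1_0(G)$. They converge weakly to the solution of (4.5) with $Y_\infty$ and $g=0$. As $j\to\infty$, these limits converge weakly to $w'$, since minimizers converge under Mosco convergence with uniform coercivity. Therefore
$$\lim_{j\to\infty}\lim_{n\to\infty}\|w_n-w'\|_{L^2(G)}=0.$$

Outside $\overline{D'}$, the difference $y=w_n-w'$ satisfies
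$$-\delta\operatorname{div}A_0\varepsilon(y)+(T1_{G\setminus D}-m_n)y=(m_n-m_\infty)w'+1_Dg_n .$$
The right side tends to zero weakly in $L^p$, hence strongly in $W^{-1,p}$. Local $L^p$ estimates, in the interior and at $\partial G$, give
$$\|y\|_{W^{1,p}(G\setminus \overline D)}\le C\|y\|_{L^2(G)}+o(1)\qquad(n\to\infty),$$
with $C$ independent of $j$. Fix $j$ large and set $\gamma=\delta+\gamma_j$ on $D$. Then
$$\limsup_{n\to\infty}\big(\|w_n\|_{L^2(G)}+\|w_n\|_{W^{1,p}(G\setminus \overline D)}\big)\le C\eta .\tag{4.6}$$
Here and below, $C$ is independent of $\eta$.

**Step 5: exact gluing.** Fix a smooth cutoff $0\le\chi\le1$ that equals $1$ near $\partial Q$ and $0$ near $\overline D$. Fix a bump $\psi$ supported in $L$. Define
$$\hat u_n=r_n+u+\chi(u_n-r_n-u)+w_n+\psi\tilde r_n .$$
Here $\tilde r_n$ is chosen by (B) so that $\int\rho_n(\hat u_n-u_n)\cdot r=0$ for all $r\in\mathcal R$. By (4.6), $|\tilde r_n|\le C\eta+o(1)$. The difference $\hat u_n-u_n$ vanishes near $\partial Q$. Set
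$$\hat\sigma_n=\gamma A_0\varepsilon(\hat u_n)\ \text{ on }D,\qquad\hat\sigma_n=\sigma+\chi(\sigma_n-\sigma)+\tau_n\ \text{ on }L .$$
Then $\hat z_n-z_n$ is null exactly when $\int_L\tau_n:\varepsilon(v)=F_n(v)$ for all smooth $v$, where
$$F_n(v)=\int_Qm_n(\hat u_n-u_n)\cdot v-\int_D\big(\gamma A_0\varepsilon(\hat u_n)-\sigma\big):\varepsilon(v)-\int_Q(1-\chi)(\sigma-\sigma_n):\varepsilon(v).$$
This functional vanishes on $\mathcal R$.

Fix $\vartheta\in C_c^\infty(G)$ equal to $1$ near $\overline D$. Let $Y_n^{\rm out}$ be the part of $Y_n$ integrated over $G\setminus D$. Testing (4.5) with $\vartheta v$ gives
$$\int_D\big(\gamma A_0\varepsilon(\hat u_n)-\sigma\big):\varepsilon(v)=\int_D(m_nw_n+g_n)\cdot v-Y_n^{\rm out}(w_n,\vartheta v).$$
Substitute this into $F_n$ and integrate the last term of $F_n$ by parts. All integrals over $D$ cancel, by the definition of $g_n$. What remains is
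$$F_n(v)=\int_L\Big(m_n(\hat u_n-u_n)+\operatorname{div}\big((1-\chi)(\sigma-\sigma_n)\big)\Big)\cdot v+Y_n^{\rm out}(w_n,\vartheta v).$$
The divergence term tends to zero weakly in $L^p$. So $F_n$ is a functional on $W^{1,p'}(L)$ of norm at most $C\eta+o(1)$. Since $L$ is a connected Lipschitz domain, (D) provides $\tau_n$ with $\|\tau_n\|_p\le C\eta+o(1)$.

Up to $L^p$ errors of this size, the new strain and stress in $L$ are convex combinations of those of $z_n$ and of the limit. Also $\operatorname{div}\hat\sigma_n=\operatorname{div}\sigma_n-m_n(\hat u_n-u_n)$. Using the convergence of products from Step 2, we get
$$[\hat z_n]_{Q'}\le2C_2s+C\eta+o(1),\qquad b_{Q'}(\hat z_n)=2s^2|Q'|I+O(\eta)+o(1).$$
At the ports inside $L$ we also have $|\Pi(\hat z_n)-sI|\le s/4+C\eta+o(1)$.

Finally, $b_Q(\hat z_n)$ is symmetric by (2.1), and $b_D(\hat z_n)$ is symmetric by the constitutive law. Hence the antisymmetric parts of the $b_{Q'}$ sum to zero. Remove them by transfers along a spanning tree of the small cubes. These transfers have size $O(\eta)+o(1)$ and do not touch $D$.

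For a sufficiently small fixed $\eta$ and all large $n$, the tuple on every $Q'$ is now $K_*$-admissible with amplitude $s$. The coefficient $\gamma$ is independent of $n$, and the strains on $D$ are bounded in $L^2$. This is the required contradiction. ∎

### 4.3 Proof of Theorem 2

We prove a quantitative version.

**Proposition 6.** Let $z$ be $K$-admissible with amplitude $s$ on a cube $Q$. We can add null fields so that $\sigma_i=\gamma A_0\varepsilon(u_i)$ almost everywhere in $Q$, for all $i$, with $C^{-1}\le\gamma\le C$. The added strains and stresses have $L^2$ norm at most $Cs|Q|^{1/2}$. The constant $C$ depends on the tuple and the cube only through $K$ and $M$.

*Proof.* Apply Lemma 5, after rescaling. Apply it again in each small cube, with $K_*$ in place of $K$, and continue. The cubes $Q'$ remaining after $n$ steps have amplitudes $s_{Q'}\ge s$ satisfying
$$\sum_{Q'}s_{Q'}^2|Q'|\le4^{-n}s^2|Q|.$$
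Their total volume therefore tends to zero. The strains and stresses added at the next step have $L^2$ norm at most $C2^{-n}s|Q|^{1/2}$. By Korn's inequality, the sum of all additions converges in $H^1_0\times L^2$ to a tuple of null fields.

No core $D$ is changed after its creation. The cores cover almost all of $Q$. On each of them, $\gamma$ and $1/\gamma$ are at most $\max(\Lambda(K),\Lambda(K_*))$. ∎

A tuple as in Theorem 2 is admissible for some $K$ and $s$, so Theorem 2 follows.

## 5. Construction of the shell

Take $H=(-\alpha,\alpha)^d$. We may shrink $H'$ and later extend $\gamma$ by $1$. So assume $H'=(-\alpha-2h_0,\alpha+2h_0)^d$ with $\alpha/h_0$ an integer. Put $S=H'\setminus\overline H$.

Our goal is to extend displacements on $\partial H$ to solutions in $S$ with zero displacement *and* zero traction on $\partial H'$.

### 5.1 A locally finite-dimensional space

For $j\ge0$, tile the layer
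$$\{\alpha+2^{-j}h_0<|x|_\infty<\alpha+2^{1-j}h_0\}$$
by cubes of side $2^{-j}h_0$. By normalizing scaled translates of one bump function, obtain a smooth partition of unity $(\phi_Q)$ on $S$. We take $\phi_Q$ supported in $\frac98Q$, so that $\phi_Q=1$ on $\frac12Q$.

Let $\mathcal X$ be the closed subspace of $H^1(S)$ consisting of the functions
$$U=\sum_Q\phi_Qr_Q,\qquad r_Q\in\mathcal R,\qquad r_Q=0\text{ in layers }0\text{ and }1.$$
These functions vanish on layer $0$.

Their traces fill $H^{1/2}(\partial H)$. Indeed, given $v\in H_0^1(H')$, take $r_Q$ to be the mean of $v$ over $Q$ in layers $j\ge2$. Poincaré's inequality shows that $U\in H^1(S)$ and $(U-v)/\operatorname{dist}(\cdot,H)\in L^2(S)$. Hence $U$ and $v$ have the same trace.

By Korn's inequality, fix $a\ge1$ such that
$$a\int|\varepsilon(v)|^2\ge2\int m|v|^2\tag{5.1}$$
both for $v\in H^1_0(H')$ and, with integrals over $S$, for $v\in\mathcal X$. Give $\mathcal X$ the inner product $\int_S a\,\varepsilon(U):\varepsilon(U')-mU\cdot U'$.

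Let $\mathcal V$ be the orthogonal complement of the elements with zero trace if $\omega>0$, and of the elements with rigid trace if $\omega=0$. The trace maps $\mathcal V$ isomorphically onto $H^{1/2}(\partial H)$ in the first case, and onto a complement of $\mathcal R$ in the second.

Merge the $\phi_Q$ of layers $0$ and $1$ into a single function $\phi_\infty$, and set $r_\infty=0$. When the index $\infty$ needs a location, we assign it to a fixed cube of layer $0$.

Consider the graph in which two cubes are adjacent if they share a face of the smaller one. Let $\mathcal N_Z$ be the ball of radius $k$ around the cube $Z$ in this graph. Fix $k$ so large that $\mathcal N_Z$ contains every cube that touches a cube touching $Z$. Require also that any two cubes of the first four layers are within distance $k$. Define seminorms on $\mathcal V$ by
$$N_Z(U)^2=\sum_{Q\in\mathcal N_Z}\|U\|^2_{H^1(Q)},\qquad N_Q^*(U)^2=\sum_{Z:\,Q\in\mathcal N_Z}N_Z(U)^2 .$$
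Their kernels have uniformly bounded codimension, and $\sum_QN_Q^*(U)^2\le C\|U\|^2_{H^1(S)}$.

Up to scaling, only finitely many local configurations occur. Equivalence of norms in finite dimensions therefore holds with uniform constants. In particular, if $Z$ lies in a layer $j\ge2$ and has side $h_Z$, and $Y$ touches $Z$, then on $\frac98Z$
$$|U|+|\nabla U|+h_Z|\nabla^2U|+h_Z^{-1}|r_Y-r_Z|\le C|Z|^{-1/2}N_Z(U).\tag{5.2}$$

### 5.2 Equilibrated stresses

For $U\in\mathcal V$ put $f(U)=a\operatorname{div}\varepsilon(U)+mU$. Orthogonality to $\phi_Zr$ gives
$$\int\phi_Zf(U)\cdot r=0\qquad(r\in\mathcal R,\ Z\ne\infty).\tag{5.3}$$
If $\omega=0$, this also holds for $Z=\infty$. The integral then equals $a\int\varepsilon(U):\varepsilon((1-\phi_\infty)r)$, and $(1-\phi_\infty)r\in\mathcal X$ has rigid trace. In this case put $W(U)=0$.

If $\omega>0$, use (B) to choose $W(U)$, linear in $U$ and compactly supported in layer $0$, so that $\phi_\infty f(U)+mW(U)$ is orthogonal to $\mathcal R$. Thus inertia absorbs the net force and torque.

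By (D), there are stresses $\tau_Z(U)$ supported in $\frac98Z$, and $\tau_\infty(U)$ supported in layers $0$ to $2$, such that for all $v$
$$\int\tau_Z(U):\varepsilon(v)=\int\phi_Zf(U)\cdot v,\qquad\int\tau_\infty(U):\varepsilon(v)=\int\big(\phi_\infty f(U)+mW(U)\big)\cdot v .$$
Choose them on an orthonormal basis of $\mathcal V/\ker N_Z$ and extend linearly. Set
$$u(U)=U+W(U),\qquad\sigma(U)=a\,\varepsilon(U)+\sum_Z\tau_Z(U),$$
where the sum includes $Z=\infty$. Extended by zero outside $H'$, these satisfy
$$\operatorname{div}\sigma(U)+mu(U)=0\quad\text{in }\mathbb R^d\setminus\overline H.\tag{5.4}$$
By (5.2) and scaling, $[u(U),\sigma(U)]_Q\le C|Q|^{-1/2}N_Q^*(U)$ on every cube.

### 5.3 Making every cube admissible

Let $b_Q(U,U')=\int_Q\sigma(U):\varepsilon(u(U'))$. These forms need not be symmetric or positive. We correct them by moving work between cubes.

A *local move* subtracts a bilinear form $X$ from one cube of some $\mathcal N_Z$ and adds it to another, where $|X(U,U')|\le CN_Z(U)N_Z(U')$. We will make a bounded number of moves for each $Z$. They are absolutely summable, so they preserve $\sum_Qb_Q$.

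**First: cancel the residual work.** For each $Z$, collect at $Z$ all the contributions of $\tau_Z$. Write $U'=\sum\phi_Yr_Y'$. By (5.3) and $r'_\infty=0$, the collected form is
$$\int\phi_Zf(U)\cdot U'=\sum_Y\int\phi_Z\phi_Yf(U)\cdot(r_Y'-r_Z'),$$
with the additional term $\int mW(U)\cdot W(U')$ when $Z=\infty$.

The summands are antisymmetric in $(Z,Y)$. By (5.2), they cancel in pairs through local moves. Each cube is left with $a\int_Q\varepsilon(U):\varepsilon(U')$. One cube also has the symmetric nonnegative $W$-term. Summing over the cubes gives
$$\int_S\sigma(U):\varepsilon(u(U))-m|u(U)|^2=\int_Sa|\varepsilon(U)|^2-m|U|^2 .\tag{5.5}$$

**Second: control the rigid parts.** Each cube $Q$ of layer $j+1$ has a face on a cube of layer $j$. Choose one such cube as its parent $Q^+$. A cube has at most $2^{d-1}$ children, each with $2^{-d}$ times its volume.

Write $e_Q=\int_Q|\varepsilon(U)|^2$, and fix a Euclidean norm on $\mathcal R$. Since $U=r_Q$ on $\frac12Q$, Korn's inequality gives
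$$\|U\|_{H^1(Q)}^2\le C\big(e_Q+|Q||r_Q|^2\big),\qquad|Q|\,|r_Q-r_{Q^+}|^2\le C(e_Q+e_{Q^+}).$$
Move the symmetric form $a2^{-d}e_{Q^+}+\theta|Q||r_{Q^+}|^2$ from $Q^+$ to $Q$. Each cube outside layer $0$ then has at least
$$\tfrac a2e_Q+a2^{-d}e_{Q^+}+\theta|Q|\big(|r_{Q^+}|^2-\tfrac12|r_Q|^2\big).$$
We have $|r_{Q^+}|^2\ge\frac34|r_Q|^2-3|r_Q-r_{Q^+}|^2$. So for small fixed $\theta$, the displayed form is at least $c\|U\|^2_{H^1(Q)}$. In layer $0$ this lower bound is trivial, since $U=0$ there and the outgoing forms vanish.

**Third: spread the energy.** For every $Z$ and all $Q,Q'\in\mathcal N_Z$, move a small fixed multiple of $\|U\|^2_{H^1(Q')}$ from $Q'$ to $Q$. Every cube now has a symmetric form bounded below by $c\,(N_Q^*)^2$.

**Implementing the moves.** Route each move along a simple path in its $\mathcal N_Z$. For the face $F$ between $Q$ and $Q'$, put
$$N_F^2=\sum_{Z:\,Q,Q'\in\mathcal N_Z}N_Z^2,\qquad\text{so that}\quad N_F\le\min(N_Q^*,N_{Q'}^*).$$
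The total form $X_F$ to be moved across $F$ is bounded by $CN_F(U)N_F(U')$. By the choice of $k$, the fields in the port $B_F$ depend only on the class of $U$ in $\mathcal V/\ker N_F$, and their size is at most $C|B_F|^{-1/2}N_F(U)$.

Apply Lemma 4 to an orthonormal basis of this quotient, with $s=C|B_F|^{-1/2}$, and extend linearly. Opening the port adds a symmetric nonnegative form $\Delta_F$ in total. Choose the transfer so that the net changes on the two sides are $X_F+\Delta_F$ and $-X_F$.

After this has been done at every face, each $b_Q$ is symmetric and
$$b_Q(U,U)\ge cN_Q^*(U)^2,\qquad[u(U),\sigma(U)]_Q\le C|Q|^{-1/2}N_Q^*(U).$$
The fields on $Q$ depend only on the class of $U$ in $\mathcal V/\ker N_Q^*$. An orthonormal basis of this quotient gives a $K$-admissible tuple with amplitude $(c/|Q|)^{1/2}$. Both $K$ and the number of fields are bounded independently of $Q$.

### 5.4 The coefficient

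Apply Proposition 6 in every cube and extend linearly. This produces a single $\gamma$ on $S$, bounded above and below by positive constants.

The additions in the ports and cubes have bounded overlap. Their norms are controlled by $N_F(U)$ and $N_Q^*(U)$, which are square summable. Their sum therefore converges in $H^1_0(S)\times L^2(S)$ to a null field on $S$. So the traces and (5.4) are preserved, and (5.5) is preserved by (2.1). We have proved the following.

**Proposition 7.** There is a bounded linear map $U\mapsto u(U)$ from $\mathcal V$ to $H^1(S)$ such that $u(U)=U$ on $\partial H$ and $u(U)=0$ on $\partial H'$. With $\sigma(U)=\gamma A_0\varepsilon(u(U))$, both (5.4) and (5.5) hold.

## 6. Proof of Theorem 1

Put
$$\mathcal B(v,v')=\int_{H'}A\varepsilon(v):\varepsilon(v')-mv\cdot v'.$$
Suppose that $v\in H^1(H')$ has the same trace on $\partial H$ as some $U\in\mathcal V$. Define $v^\flat\in H_0^1(H')$ to be $v$ in $H$ and $u(U)$ in $S$. By (5.4),
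$$\mathcal B(v^\flat,y)=0\qquad\text{for every }y\in H^1(H')\text{ that vanishes in }H.\tag{6.1}$$
Let $w$ be a solution in $\Omega$.

**(a)** Subtract a rigid motion from $w$ so that $w^\flat$ is defined. Since $w-w^\flat$ vanishes in $H$,
$$0=\mathcal B(w,w^\flat)=\mathcal B(w^\flat,w^\flat)\ge\int_HA\varepsilon(w):\varepsilon(w).$$
Hence $w$ is rigid in $H$.

**(b)** For $\omega>0$, $v^\flat$ is defined for every $v\in H^1(H')$. Using (6.1) twice,
$$\mathcal B(w^\flat,v)=\mathcal B(w^\flat,v^\flat)=\mathcal B(w,v^\flat)=0 .$$
Thus $w^\flat$, extended by zero, is a solution in $\Omega$. So is $w-w^\flat$, which vanishes in $H$.

**(c)** By (5.5),
$$\mathcal B(v^\flat,v^\flat)=\int_H\big(A\varepsilon(v):\varepsilon(v)-m|v|^2\big)+\int_S\big(a|\varepsilon(U)|^2-m|U|^2\big).\tag{6.2}$$
This is a bounded quadratic form in $v|_H\in H^1(H)$. By the proof of (b), $w|_H$ lies in the kernel of the associated operator.

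Suppose that $A\ge a\,\mathrm{Id}$ on $H$. Apply (5.1) to the function equal to $v$ in $H$ and to $U$ in $S$. Together with Korn's inequality, this shows that (6.2) is coercive. Hence $w=0$ in $H$.

Finally, replace an arbitrary $A|_H$ by $tA|_H$. The second integral in (6.2) is nonnegative. For $\operatorname{Re}t>0$, the associated operator is therefore a compact perturbation of a coercive operator, and it depends analytically on $t$. It is invertible for large real $t$. By the analytic Fredholm theorem, it is invertible outside a discrete set. For every such $t$, all solutions vanish in $H$. ∎
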